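\documentclass[a4paper,11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{remark}{Remark}
\newtheorem{hypothesis}{Hypothesis}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\dd}{\,{\rm d}}
\newcommand{\ve}{\varepsilon}
\newcommand{\one}{\mathbf{1}}
\newcommand{\re}{\operatorname{Re}}

\title{Fluid approximation and superdiffusion for the Lorentz gas in quasicrystals}
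\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{82C40, 52C23, 60F17, 37A17}
\keywords{Lorentz gas; quasicrystal; Boltzmann--Grad limit; anomalous diffusion; heavy tails; spectral theory}

\begin{document}

\begin{abstract}
We determine the long-time behaviour of the Boltzmann--Grad limit of the Lorentz gas whose scatterers form a \emph{quasicrystal}. The results hold for every regular cut-and-project set in dimension $d\ge2$, including the vertex sets of the Penrose and Ammann--Beenker tilings. We prove that the probability of flying freely for a time $t$ is asymptotic to $c_*/t$, that the particle converges to a Brownian motion in the \emph{superdiffusive} scaling $\sqrt{t\log t}$, and that the velocity autocorrelation is asymptotic to $c_*/t$. The limit theorem extends the one of Marklof and T\'oth [CMP, 2016] for lattices. We use a spectral reduction similar to that of Bouin, Kanzler and Mouhot for kinetic equations with heavy-tailed equilibria. The main obstacle is that the collision kernel of a quasicrystal is not explicit. We derive all the properties we need from its $\SL_d(\R)$-symmetry.
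\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and main results}\label{s:intro}

The \emph{Lorentz gas}, proposed in 1905 as a model for electrons in a metal, consists of a point particle reflected by fixed spherical scatterers. Its low-density (Boltzmann--Grad) limit depends on how the scatterers are arranged. A Poisson configuration leads to the linear Boltzmann equation \cite{Sp}, and then to classical diffusion. A lattice leads to a transport equation on a larger phase space \cite{CG,MS1}, and then to superdiffusion \cite{MT}. Marklof and Str\"ombergsson \cite{MS3,MS5} also derived the kinetic equation for \emph{quasicrystals}. The purpose of this article is to find its macroscopic limit.

Let $d\ge2$, let $\Lambda_0$ be a lattice in $\R^d\times\R^m$, and let $\cA$ be the closure of its projection to $\R^m$. Let $W_0\subset\cA$ be bounded, with non-empty interior and with boundary of Haar measure zero in $\cA$. The associated \emph{regular cut-and-project set} is
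\begin{equation}\label{d:P}
\cP=\{x\in\R^d:\ (x,w)\in\Lambda_0\text{ for some }w\in W_0\},
\end{equation}
where, as usual, $w$ is assumed to be determined by $x$. In the Boltzmann--Grad limit $\Lambda_0$ is replaced by a random lattice. We describe the limit in a setting which retains only what the proofs use, with the following notation.
\begin{itemize}
\item $A$ is a second countable locally compact abelian group with Haar measure $\dd w$, and $G=\R^d\times A$. The dual group $\hat G=\R^d\times\hat A$ carries the dual Haar measure, and $\chi_u$ is the character associated with $u\in\hat G$.
\item The first component of a point of $G$ or $\hat G$ is called \emph{physical}. Linear maps of $\R^d$ act on this component only.
\item For a lattice $\Lambda\subset G$, its annihilator $\Lambda^*\subset\hat G$ is the dual lattice. For a discrete subgroup $M\subset\hat G$, its annihilator is $M^\perp\subset G$. The group $G/M^\perp$ is compact.
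\item For $v\in\mathbb S^{d-1}$, $D_v$ is the open unit ball of the hyperplane $v^\perp$, and $|D|$ is its volume.
\item Constants in $\lesssim$ may depend on $d$, on the law of the lattice, on the window and on fixed exponents.
\end{itemize}

\begin{hypothesis}[Invariant lattice]\label{h:1}
$\Lambda$ is a random lattice of covolume one in $G$, whose law is invariant under $\SL_d(\R)$. Almost surely, its projection to $\R^d$ is injective and its projection to $A$ is dense.
\end{hypothesis}

\begin{hypothesis}[Window]\label{h:2}
$W\subset A$ is non-empty, open and relatively compact.
\end{hypothesis}

Seen from a scatterer with \emph{mark} $w\in W$, the configuration is
\[
\cP_w=\{x:\ (x,w_1)\in\Lambda,\ w+w_1\in W\},
\]
and the point $x$ has mark $w+w_1$. Collisions are described by the space
\[
\Omega=\{(v,s,w):\ v\in\mathbb S^{d-1},\ s\in D_v,\ w\in W\},
\]
with the probability measure $\pi$ proportional to $\dd v\dd s\dd w$.

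A particle leaving a scatterer in the state $X=(v,s,w)$ performs the following \emph{flight}. Draw an independent copy of $\Lambda$. Among the points of $\cP_w$ of the form
\[
x=\xi v+s-b,\qquad \xi>0,\quad b\in D_v,
\]
select the one with the smallest $\xi$, and call $w'$ its mark. The particle moves with velocity $v$ for a time $\xi$ and hits this scatterer with impact parameter $b$. It leaves in the state $X'=\sigma(v,b,w')=(v^+,s^+,w')$ given by specular reflection:
\[
n=b-\sqrt{1-|b|^2}\,v,\qquad v^+=v-2(v\cdot n)n,\qquad s^+=n-(n\cdot v^+)v^+ .
\]
The map $\sigma$ is a bijection of $\Omega$, and it preserves $\pi$ because $\dd v\dd b=|v\cdot n|\dd v\dd n$. We check in Section \ref{ss:flight} that the flight is well defined, that $(\xi,b,w')$ has a density $K(X;\xi,b,w')$, that $\pi$ is invariant, and that the mean of $\xi$ under $\pi$ is $\bar\xi=(|D||W|)^{-1}$.

Let $Q(t)$ and $V(t)$ be the position and the velocity of the particle, $\tau(t)$ the time until the next collision, and $Y(t)=(v,b,w)$ the data of that collision. The process $(Q,\tau,Y)$ is Markovian, with forward equation
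\begin{equation}\label{eq:kin}
\partial_tf+v\cdot\nabla_qf=\cL f:=\partial_\tau f+\int_{D_v\times W}K(v,s,w_0;\tau,b,w)\,f\big(t,q,0,\sigma^{-1}(v,s,w_0)\big)\dd s\dd w_0 .
\end{equation}
By a solution we mean the density transported by this process. The equilibrium $\cM$ is the stationary law of $(\tau,Y)$, given by
\begin{equation}\label{d:M}
\int\psi\dd\cM=\bar\xi^{-1}\,\E\int_0^\xi\psi(\tau,v,b,w')\dd\tau,\qquad X\sim\pi .
\end{equation}
Its tail $F(t):=\cM(\tau>t)$ is the probability of having no collision before time $t$.

The link with \eqref{d:P} is as follows. By Ratner's theorem \cite{Ra}, the closure of the orbit $\SL_d(\R)\Lambda_0$ in the space of lattices is $H\Lambda_0$, for a closed connected group $H\subset\SL_{d+m}(\R)$ containing $\SL_d(\R)$, and it carries an $H$-invariant probability measure. This random lattice and the interior of $W_0$ give a pair $(\Lambda,W)$ satisfying our hypotheses (Section \ref{ss:qc}). Now centre a ball of radius $r$ at each point of $\cP$. Let $q_r$ be a unit speed billiard trajectory, and set $Q_r(t)=r^{d-1}q_r(r^{1-d}t)$. The main theorems of \cite{MS5}, applied to \eqref{d:P} in Section 5.3 of that work, state that \emph{if $(Q_r(0),\dot Q_r(0))$ has a fixed absolutely continuous law, then $Q_r$ converges in law to $Q$ as $r\to0$, where $(\tau,b,w)$ is initially distributed according to $\cM$ conditioned on $v$.} We use this result only to interpret our theorem.

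For a bounded open set $Z\subset\R^d$ and a discrete subgroup $M\subset\hat G$, let $\vartheta_Z(M)$ be the Haar probability of the set of cosets in $G/M^\perp$ which miss $Z\times W$. With the cylinder $Z_1=(0,1)e_1+D_{e_1}$, we define
\begin{equation}\label{d:c}
c_*:=\E\sum_{\ell}\vartheta_{Z_1}\big(\Lambda^*\cap(\ell\times\hat A)\big),\qquad \kappa:=\frac{c_*}{d},
\end{equation}
where $\ell$ runs over the lines through the origin of $\R^d$. Finally, we rescale \eqref{eq:kin} into
\begin{equation}\label{eq:eps}
\gamma(\ve)\,\partial_tf_\ve+\ve\,v\cdot\nabla_qf_\ve=\cL f_\ve,\qquad\gamma(\ve):=\ve^2\log(1/\ve).
\end{equation}

\begin{theorem}[Superdiffusive macroscopic limit]\label{t:main}
Assume Hypotheses \ref{h:1} and \ref{h:2}. In particular, the scatterers may form any regular cut-and-project set in dimension $d\ge2$. Then $0<c_*<\infty$ and the following holds.
\begin{itemize}
\item[(i)] $F(t)\sim c_*/t$ as $t\to\infty$.
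\item[(ii)] Let $f_\ve$ solve \eqref{eq:eps} with $f_\ve(0)=h_I\cM$ and $h_I\in L^2(\dd q\otimes\cM)$. As $\ve\to0$, the spatial density $\rho_\ve$ of $f_\ve$ converges in $L^\infty(\R_+;L^2(\R^d))$ to the solution of
\[
\partial_t\rho=\kappa\,\Delta\rho,\qquad\rho(0)=\int h_I\dd\cM .
\]
\item[(iii)] If the law of $(\tau(0),Y(0))$ is absolutely continuous with respect to $\cM$, then
\[
t\mapsto\frac{Q(Tt)-Q(0)}{\sqrt{\kappa\,T\log T}}
\]
converges in law in $C([0,1];\R^d)$ to a standard Brownian motion as $T\to\infty$.
\item[(iv)] If this law is $\cM$, or $\cM$ conditioned on $v$, then as $t\to\infty$
\[
\E\,V(0)\cdot V(t)\sim\frac{c_*}{t},\qquad\E\,|Q(t)-Q(0)|^2\sim2c_*\,t\log t .
\]
\end{itemize}
\end{theorem}

The mean square displacement in (iv) is twice the second moment suggested by (iii). As in \cite{MT}, the limit $r\to0$ is taken first. We make no claim for scatterers of fixed radius.

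\begin{remark}
Let $A=\R^m$, let $W$ be convex, and let $\Lambda$ follow the Haar measure on unimodular lattices, which is the case for generic $\Lambda_0$. The groups in \eqref{d:c} are then cyclic, and Siegel's formula for primitive vectors gives
\[
c_*=\frac1{2\zeta(d+m)}\int_{\R^{d+m}}\Big(1-\sup_{y,y'\in Z_1\times W}u\cdot(y-y')\Big)_+\dd u .
\]
For $m=0$ this equals $|D|/(2^{d-1}d(d+1)\zeta(d))$, in agreement with \cite{MS2,MT}.
\end{remark}

Anomalous transport in the \emph{periodic} Lorentz gas has a long history. For the planar gas with infinite horizon, Friedman and Martin \cite{FM} predicted velocity correlations of order $1/t$, and Bleher \cite{Bl} identified the scaling $\sqrt{t\log t}$. The limit theorems are due to Sz\'asz and Varj\'u \cite{SV} and to Dolgopyat and Chernov \cite{DC}. The bound $O(1/t)$ on correlations is due to B\'alint, Butterley and Melbourne \cite{BBM}. The doubling of the second moment was proved for billiards with cusps in \cite{BCD}, and is discussed for the Lorentz gas by Dettmann \cite{De}. In the Boltzmann--Grad limit, the tail of the free path was bounded in \cite{BGW}, and its asymptotics were computed in all dimensions in \cite{MS2}. The work closest to ours is that of Marklof and T\'oth \cite{MT}, who proved (iii) for lattices using the fine kernel estimates of \cite{MS2}.

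Much less is known for aperiodic configurations, see the survey \cite{Ma}. The answer cannot be guessed from the periodic case, since unions of incommensurable lattices have lighter tails \cite{MS4}. For quasicrystals, the limit law $F$ was constructed in \cite{MS3}, and numerical studies can be found in \cite{We,KS}. R\"uhr, Smilansky and Weiss \cite{RSW} classified the possible groups $H$ and proved first and second moment formulas. Hammarhjelm, Str\"ombergsson and Yu \cite{HSY} obtained a tail asymptotic related to (i), for gaps between directions in certain planar quasicrystals built from real quadratic fields. To our knowledge, (i) was open for general cut-and-project sets, (ii) and (iii) were not known for any aperiodic one, and the correlation asymptotic in (iv) is new even for lattices.

Our formulation in terms of a fluid mode follows the work of Bouin, Kanzler and Mouhot \cite{BKM}, which builds on \cite{EP,BM} and concerns collision operators with heavy-tailed equilibria and no spectral gap. There, a change of weight turns the collision operator into a compact perturbation of the identity. The projector on the invariants is split off and the rest is inverted, which leaves a finite-dimensional equation. The scaling of that equation is then read from the tail of the equilibrium, cut off where transport and collisions balance. We take similar steps for \eqref{eq:kin}, with the passage to collision times in the role of the weight. In this form the argument is also close to the Nagaev method for variables of infinite variance \cite{BG}, and to the Laplace--Fourier method of \cite{MMM}. In \cite{BKM} the tail, the compactness and the list of invariants are hypotheses. Here they have to be proved, and this is our main task.

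Section \ref{s:strategy} states the three intermediate results. Section \ref{s:tail} computes the tail of the equilibrium. Section \ref{s:mode} constructs the fluid mode, and Section \ref{s:scaling} finds the scaling of the reduced equation. The proof of Theorem \ref{t:main} is completed in Section \ref{s:conv}.

\section{Strategy of the proof of Theorem \ref{t:main}}\label{s:strategy}

From now on $(X,\xi,X')$ denotes one flight with $X\sim\pi$. We write $\langle f\rangle=\int f\dd\pi$ and $\Pi f=\langle f\rangle$, and $\|\cdot\|_p$ is the norm of $L^p=L^p(\Omega,\pi)$. The first result contains Theorem \ref{t:main}(i).

\begin{proposition}[Tail of the equilibrium]\label{p:tail}
We have $0<c_*<\infty$ and, as $t\to\infty$,
\begin{equation}\label{e:tail}
F(t)\sim c_*t^{-1},\qquad\PP(\xi>t)\sim\bar\xi\,c_*t^{-2}.
\end{equation}
Moreover, uniformly in the conditioning,
\begin{equation}\label{e:unif}
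\PP(\xi>t\mid X)+\PP(\xi>t\mid X')\lesssim t^{-1}.
\end{equation}
\end{proposition}

Thus $\xi$ has infinite variance. Its conditional means are much better behaved. Indeed, interpolating between \eqref{e:tail} and \eqref{e:unif} gives $\|\PP(\xi>t\mid X)\|_p\lesssim t^{-1-1/p}$, and likewise for $X'$. By Minkowski's inequality,
\begin{equation}\label{e:mom}
\E[\xi^a\mid X],\ \E[\xi^a\mid X']\in L^p\qquad\text{for }1\le p<\infty,\quad0<a<1+\tfrac1p .
\end{equation}

After a Laplace transform in time and a Fourier transform in space, the dynamics is governed by the operators
\[
\cK_{z,k}f(X):=\E\big[e^{-(z-ik\cdot v)\xi}f(X')\mid X\big],\qquad\re z\ge0,\quad k\in\R^d .
\]
They are contractions of every $L^p$. We set $\cK=\cK_{0,0}$ and $\eta=|z|+|k|$. A priori the marks could carry extra invariants, each with its own fluid mode. The next result shows that mass is the only one.

\begin{proposition}[Construction of the fluid mode]\label{p:mode}
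Let $1<p<\infty$. The powers of $\cS:=\cK-\Pi$ decay exponentially in the operator norm of $L^p$. For small $\eta$, the operator $B:=1-\cK_{z,k}+\Pi$ has a uniformly bounded inverse on $L^p$. Define the \emph{fluid mode} $\phi:=B^{-1}1$ and the \emph{dispersion function} $\cD(z,k):=1-\langle\phi\rangle$. Then
\begin{equation}\label{e:mode}
\|\phi-1\|_2\lesssim\eta,\qquad|\langle B^{-1}g\rangle-\langle g\rangle|\lesssim\eta\|g\|_2,
\end{equation}
and every solution $r\in L^2$ of $(1-\cK_{z,k})r=g$ satisfies
\begin{equation}\label{e:red}
r=B^{-1}g+\langle r\rangle\phi,\qquad\cD(z,k)\,\langle r\rangle=\langle B^{-1}g\rangle .
\end{equation}
\end{proposition}

The time scale and the diffusion coefficient are determined by the scalar $\cD$.

\begin{proposition}[Scaling of the dispersion function]\label{p:scaling}
For fixed $\lambda>0$ and $k\neq0$,
\[
\lim_{\ve\to0}\frac{\cD(\lambda\gamma(\ve),\ve k)}{\gamma(\ve)}=\bar\xi\,(\lambda+\kappa|k|^2).
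\]
\end{proposition}

Propositions \ref{p:tail} and \ref{p:mode} rest on one observation. Condition the lattice to contain a given point, and use $\SL_d(\R)$ to stretch the physical directions transverse to it. In the limit only the lattice points above one physical line remain. Applied to $\Lambda^*$, this describes very long flights. Applied to $\Lambda$, it describes very short ones.

\section{Tail of the equilibrium (Proof of Proposition \ref{p:tail})}\label{s:tail}

\subsection{The mean value formula}

Duality exchanges the two projection properties in Hypothesis \ref{h:1}, and $(g\Lambda)^*=g^{-T}\Lambda^*$. Hence $\Lambda^*$ satisfies Hypothesis \ref{h:1} in $\hat G$. We also recall the density formula \cite{Sc}: for a lattice of covolume one with these two properties, and for $h\in C_c(A)$,
\begin{equation}\label{e:dens}
\frac{n(r)}{|B_r|}\longrightarrow\int_Ah\dd w\quad\text{as }r\to\infty,\qquad n(r):=\sum_{(x,w)\in\Lambda,\ 0<|x|\le r}h(w),
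\end{equation}
where $B_r\subset\R^d$ is the ball of radius $r$.

For the measures given by Ratner's theorem, the Siegel formula contained in the next lemma is known \cite{MS3,RSW}. We give a short general proof, by the averaging over rotations used by Veech \cite{Ve} and by Eskin and Masur \cite{EM}.

\begin{lemma}\label{l:palm}
There are probability measures $\PP_y$ on lattices, indexed by $y=(x,w)\in G$ with $x\ne0$, such that for every measurable $\Psi\ge0$
\begin{equation}\label{e:palm}
\E\sum_{y\in\Lambda\setminus0}\Psi(y,\Lambda)=\int_G\E_y\Psi(y,\Lambda)\dd y .
\end{equation}
For almost every $w$, we have $\PP_{(gx,w)}=g_*\PP_{(x,w)}$ for all $x\neq0$ and all $g\in\SL_d(\R)$. The same holds for $\Lambda^*$, with measures $\PP^*_u$.
\end{lemma}

\begin{proof}
Fix $0\le h\in C_c(A)$ and put $N(\Lambda)=n(1)$. Let $g_T=\operatorname{diag}(T^{1-d},T,\dots,T)$, and let $\nu_T$ be the law of $1/|g_TOe_1|$ for a uniform rotation $O$. Then
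\[
N_T(\Lambda):=\int_{\mathrm{SO}(d)}N(g_TO\Lambda)\dd O=\int\frac{n(r)}{|B_r|}\,|B_r|\,\nu_T(\dd r).
\]
Since $g_TO$ preserves volume, the measure $|B_r|\nu_T(\dd r)$ has mass $|B_1|$. Its mass on any bounded interval tends to zero as $T\to\infty$, because $\nu_T$ concentrates at $0$. The function $n$ vanishes near $0$, so $n(r)/|B_r|$ is bounded. By \eqref{e:dens}, $N_T\to I:=|B_1|\int h$ almost surely.

By invariance $\E N=\E N_T$, and Fatou's lemma gives $\E N\ge I$. By invariance and concavity, $\E\min(N,L)\le\E\min(N_T,L)\to\min(I,L)$ for every $L>0$. Therefore $\E N=I$. It follows that $\E\sum_{y\neq0}h(w)\delta_x$ is an $\SL_d(\R)$-invariant Radon measure on $\R^d\setminus0$, hence equal to $(\int h)\dd x$. So the measure $\E\sum_{y\ne0}\delta_{(y,\Lambda)}$ has first marginal $\dd y$, and \eqref{e:palm} is its disintegration.

For each $g$, equivariance holds for almost every $y$, by uniqueness of the disintegration. By Fubini's theorem there is $x_0$ such that, for almost every $w$, $\PP_{(gx_0,w)}=g_*\PP_{(x_0,w)}$ for almost every $g$. Replacing $g$ by $gg_0$, where $g_0x_0=x_0$, shows that $\PP_{(x_0,w)}$ is invariant under the stabiliser of $x_0$. We may thus take this identity as the definition of $\PP_{(gx_0,w)}$ for all $g$.
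\end{proof}

\subsection{Large holes}

The use of Fourier series to bound free paths goes back to \cite{BGW}. The limit below is an analogue of Dettmann's sum over horizons \cite{De}.

\begin{lemma}\label{l:hole}
Let $Z\subset\R^d$ be non-empty, bounded and open. Then
\begin{equation}\label{e:hole1}
\PP\big(\text{some translate of }\Lambda\text{ misses }RZ\times W\big)\le C_ZR^{-d},
\end{equation}
and, with $M_\ell=\Lambda^*\cap(\ell\times\hat A)$,
\begin{equation}\label{e:hole2}
\lim_{R\to\infty}R^d\,\E\,\vartheta_{RZ}(\Lambda^*)=\E\sum_\ell\vartheta_Z(M_\ell)\in(0,\infty).
\end{equation}
\end{lemma}

\begin{proof}
\emph{Step 1: Poisson summation.} Choose a continuous $f=f_1\otimes f_2\ge0$ with
\[
\{f>0\}=Z\times W,\qquad\hat f(0)=1,\qquad f_1\in C_c^\infty(\R^d),\qquad\hat f_2\in L^1(\hat A).
\]
For $f_2$ one can take a rapidly convergent series of convolutions of two indicator functions of small open sets. For a discrete subgroup $M\subset\hat G$, set $S(M)=\sum_{u\in M\setminus0}|\hat f(u)|$.

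If $S(M)<\infty$, then $f_M:=\sum_{u\in M}\hat f(u)\chi_u$ is the integral of $f$ along the cosets of $M^\perp$. It vanishes exactly on the cosets which miss $Z\times W$. Since $f_M\ge1-S(M)$, there is no such coset when $S(M)<1$. If $M\subset M'$, then $G/M'^\perp\to G/M^\perp$ preserves the Haar probability, and $|f_{M'}-f_M|\le S(M')-S(M)$. Consequently
\begin{equation}\label{e:sand}
\vartheta_Z(M)\le\vartheta_Z(M')\le\operatorname{Haar}\big\{f_M\le S(M')-S(M)\big\}.
\end{equation}
Let $\delta_R$ be the physical dilation by $R$. A translate of $\Lambda$ misses $RZ\times W$ if and only if the corresponding translate of $\delta_R^{-1}\Lambda$ misses $Z\times W$. The dual of $\delta_R^{-1}\Lambda$ is $\delta_R\Lambda^*$. By \eqref{e:palm}, $\E\,S(\delta_R\Lambda^*)=R^{-d}\|\hat f\|_{L^1}$, and Markov's inequality gives \eqref{e:hole1}.

\emph{Step 2: unfolding.} Put $\psi=\vartheta_Z/S$, with $\psi=0$ where $S=0$. By Step 1, $0\le\psi\le1$. For $u=(u_1,u_2)\in\hat G$, let $g\in\SL_d(\R)$ multiply $u_1$ by $R^{-1}$ and its orthogonal complement by $R^{1/(d-1)}$. The map $\Theta_{u,R}:=\delta_Rg$ fixes $u_1$ and multiplies its orthogonal complement by $R^{d/(d-1)}$. Lemma \ref{l:palm} gives
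\begin{align*}
R^d\,\E\,\vartheta_{RZ}(\Lambda^*)&=R^d\,\E\sum_{u\in\Lambda^*\setminus0}|\hat f(\delta_Ru)|\,\psi(\delta_R\Lambda^*)\\
&=\int|\hat f(u)|\,\E^*_{\delta_R^{-1}u}\psi(\delta_R\Lambda^*)\dd u=\int|\hat f(u)|\,\E^*_u\psi(\Theta_{u,R}\Lambda^*)\dd u .
\end{align*}

\emph{Step 3: the limit.} Let $\ell=\R u_1$. The map $\Theta_{u,R}$ fixes $M_\ell$ pointwise, and sends the physical part of every other $u'\in\Lambda^*$ to infinity as $R\to\infty$. For $R\ge1$,
\[
|\hat f(\Theta_{u,R}u')|\le C(1+|u_1'|)^{-d-1}|\hat f_2(u_2')| .
\]
By \eqref{e:palm}, the right-hand side is summable over $\Lambda^*$ almost surely, hence also $\PP_u^*$-almost surely for almost every $u$. Therefore $S(\Theta_{u,R}\Lambda^*)\to S(M_\ell)$. Then \eqref{e:sand} gives $\vartheta_Z(\Theta_{u,R}\Lambda^*)\to\vartheta_Z(M_\ell)$. Since $S(M_\ell)\ge|\hat f(u)|$, the quotient $\psi$ converges wherever $\hat f(u)\ne0$. By dominated convergence and \eqref{e:palm}, the limit in \eqref{e:hole2} exists, is at most $\|\hat f\|_{L^1}$, and equals
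\[
\E\sum_{u\in\Lambda^*\setminus0}|\hat f(u)|\,\psi(M_{\R u_1})=\E\sum_\ell\vartheta_Z(M_\ell).
\]
In the last step we used that the sets $M_\ell\setminus0$ partition $\Lambda^*\setminus0$.

\emph{Step 4: positivity.} The $u$ such that $\re\chi_u>0$ on $Z\times W$ form a neighbourhood of $0$ in $\hat G$. By \eqref{e:palm}, it contains a non-zero $u\in\Lambda^*$ with positive probability. For such $u$, the character $\chi_u$ identifies $G/(\Z u)^\perp$ with the circle and maps $Z\times W$ into a half-circle. Hence $\vartheta_Z(M_{\R u_1})\ge\vartheta_Z(\Z u)\ge1/2$.
\end{proof}

\subsection{The flight}\label{ss:flight}

Fix $v$ and put $Z_{v,t}=(0,t)v+D_v$. This is the image of $t^{1/d}Z_1$ under an element of $\SL_d(\R)$. If $\xi>t$, then $\Lambda$ misses $(s+Z_{v,t})\times(W-w)$. So \eqref{e:hole1} gives $\PP(\xi>t\mid X)\lesssim1/t$, and $\xi$ is finite. By \eqref{e:palm}, almost surely no non-zero point of $\Lambda$ has its physical part orthogonal to $v$. Hence the first scatterer is unique. Again by \eqref{e:palm}, $(\xi,b,w')$ has the density
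\begin{equation}\label{e:K}
K(v,s,w;\xi,b,w')=\PP_{(\xi v+s-b,\,w'-w)}\big(\cP_w\cap(s+Z_{v,\xi})=\emptyset\big)\le1 .
\end{equation}

For fixed $\Lambda$ and $v$, the map $(s,w)\mapsto(b,w')$ is a piecewise translation of $D_v\times W$. Its inverse is the same map for $-v$, with the same flight time. It therefore preserves $\dd s\dd w$. So, for $X\sim\pi$, the triple $(v,b,w')$ has law $\pi$ and is independent of $\Lambda$. This proves that $X'\sim\pi$, and the bound for $-v$ gives the second half of \eqref{e:unif}.

The same map describes the first return of the flow $y\mapsto y+(tv,0)$ on $G/\Lambda$ to the section $D_v\times(-W)$. By \eqref{e:hole1}, almost surely every orbit meets the section in both time directions. Hence the points $(s+tv,-w)$ with $0\le t<\xi$ form a fundamental domain for $\Lambda$. Its volume is one, so $\E\xi=\bar\xi$. The points whose next return occurs after time $t$ have volume $\int(\xi-t)_+\dd s\dd w$. Up to a null set, they represent the cosets which miss $-(Z_{v,t}\times W)$. With \eqref{d:M} and Lemma \ref{l:hole},
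\[
F(t)=\bar\xi^{-1}\int_t^\infty\PP(\xi>t')\dd t'=\E\,\vartheta_{t^{1/d}Z_1}(\Lambda^*)\sim\frac{c_*}{t}.
\]
The monotone density theorem gives the second part of \eqref{e:tail}. This proves Proposition \ref{p:tail}.

\subsection{Cut-and-project sets satisfy the hypotheses}\label{ss:qc}

Let $\Lambda_0$, $\cA$, $W_0$ and $H$ be as in Section \ref{s:intro}, and put $\Delta=\{w:(0,w)\in\Lambda_0\}$. Every lattice in $\SL_d(\R)\Lambda_0$ contains $\{0\}\times\Delta$ and lies in $\R^d\times\cA$. These conditions are closed, so they hold on $H\Lambda_0$. Each $h\Lambda_0$ thus descends to a lattice $\Lambda$ in $\R^d\times A$, where $A=\cA/\Delta$. Its covolume does not depend on $h$, and we normalise $\dd w$ to make it one.

For $w\in\Delta$, the continuous map $h\mapsto h^{-1}(0,w)$ takes values in $\Lambda_0$, so $H$ fixes $(0,w)$. For any other $y\in\Lambda_0$, the physical part of $hy$ is an analytic function on $H$ which is non-zero at the identity, hence almost everywhere. So almost surely the only points of $h\Lambda_0$ with zero physical part are those of $\{0\}\times\Delta$. This is the injectivity in Hypothesis \ref{h:1}. The same argument for the dual of $\Lambda_0$ in $\R^{d+m}$ shows that, almost surely, the projection of $h\Lambda_0$ to $\R^m$ has the same annihilator as $\cA$. It is therefore dense in $\cA$.

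Finally, since $w$ is determined by $x$ in \eqref{d:P}, the interior of $W_0$ injects into $A$. We call $W$ its image. For almost every mark, no scatterer has its mark on $\partial W_0$, so removing the boundary does not change the process.

\section{Construction of the fluid mode (Proof of Proposition \ref{p:mode})}\label{s:mode}

\subsection{Compactness}

\begin{lemma}\label{l:comp}
The operator $\cK^2$ is compact on $L^2$.
\end{lemma}

\begin{proof}
Let $\cK_\flat f(X)=\E[\one_{\{\xi\le T,\,|b|\le1-T^{-2}\}}f(X')\mid X]$. By \eqref{e:unif} and $K\le1$, the excluded event has conditional probability $O(1/T)$, uniformly in $X$. The Cauchy--Schwarz inequality and the invariance of $\pi$ give $\|\cK-\cK_\flat\|\lesssim T^{-1/2}$.

On the retained event, $(b,w')$ has density at most $T$. The map $b\mapsto v^+$ is a diffeomorphism from $D_v$ onto $\mathbb S^{d-1}\setminus\{v\}$, so $v^+$ has a bounded density as well. Given $X'$, the impact parameter and the mark $(b',w'')$ of a second retained flight again have density at most $T$. Hence $(v^+,b',w'')$, and its image under $\sigma$, have a bounded density with respect to $\pi$, uniformly in $X$. So $\cK_\flat^2$ is a Hilbert--Schmidt operator, and we let $T\to\infty$.
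\end{proof}

\subsection{Short flights and the invariants}

Two points of $\cP_w$ are called \emph{mutually visible} if the open segment between them contains no point of $\cP_w$. Set
\[
\Gamma(w,w'):=\PP_{(x,\,w'-w)}(0\text{ and }x\text{ are mutually visible in }\cP_w).
\]
By Lemma \ref{l:palm} this does not depend on $x$. By \eqref{e:K} and convexity, $K\le\Gamma(w,w')$.

\begin{lemma}\label{l:short}
For almost every $(w,w')$ and all $s\ne b$, $K(v,s,w;\xi,b,w')\to\Gamma(w,w')$ as $\xi\to0$.
\end{lemma}

\begin{proof}
Let $x=\xi v+s-b$ and $C_\xi=s+Z_{v,\xi}$. Choose an orthonormal basis $(\epsilon_j)$ with $\epsilon_1=x/|x|$ and with $\epsilon_2$ in the plane spanned by $v$ and $s-b$. Then $\epsilon_2=\pm v+O(\xi)$. On $C_\xi$ all coordinates are bounded, and the second one is $O(\xi)$. With $\delta=\xi^{1/(d-1)}$ and a suitable sign, define $g\in\SL_d(\R)$ by
\[
g\epsilon_1=|x|^{-1}e_1,\qquad g\epsilon_2=\pm|x|\delta^{2-d}e_2,\qquad g\epsilon_j=\delta e_j\quad(j\ge3).
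\]
Since $gx=e_1$, equivariance gives $K=\PP_{(e_1,w'-w)}(\cP_w\cap gC_\xi=\emptyset)$. The sets $gC_\xi$ are uniformly bounded and lie within $O(\delta)$ of the axis $\R e_1$. They meet this axis exactly in $(0,1)e_1$. As $\cP_w$ is locally finite, dominated convergence concludes the proof.
\end{proof}

\begin{lemma}\label{l:inv}
If $\cK f=\mu f$ with $|\mu|=1$ and $0\ne f\in L^2$, then $\mu=1$ and $f$ is constant.
\end{lemma}

\begin{proof}
Expanding the square gives $\E|f(X')-\mu f(X)|^2=0$. By Lemma \ref{l:short},
\begin{equation}\label{e:inv}
f\circ\sigma(v,b,w')=\mu f(v,s,w)\quad\text{for almost every }(v,s,b,w,w')\text{ with }\Gamma(w,w')>0 .
\end{equation}
In one flight both $w$ and $w'$ are uniform on $W$, and $K\le\Gamma$. So almost every section of $\{\Gamma>0\}$, in either variable, has positive measure. Hence \eqref{e:inv} shows that $f$ does not depend on $s$ and that $f\circ\sigma$ does not depend on $b$. As $b$ varies, $v^+$ covers the sphere except for one point. Thus $f$ depends only on the mark, and $f(w')=\mu f(w)$ almost everywhere on $\{\Gamma>0\}$.

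By \eqref{e:palm}, for almost every $(\Lambda,w)$ this relation holds for the mark $w'$ of every point of $\cP_w$ visible from the origin. Moving the origin to another point of $\cP_w$ translates $w$ by one of countably many elements. So, for almost every $(\Lambda,w)$, the relation holds for the marks of \emph{every} ordered pair of mutually visible points.

Any two points of $\cP_w$ are joined by a finite chain of such pairs, along the segment between them. There are also three points which are pairwise visible. Indeed, $\cP_w$ is not contained in a line, by \eqref{e:dens}, and we can take a non-degenerate triangle with vertices in $\cP_w$ containing the fewest points of $\cP_w$. The values of $f$ at its vertices satisfy $f_2=\mu f_1$, $f_3=\mu f_2$ and $f_3=\mu f_1$.

If $\mu\ne1$, this forces $f_1=0$. Following a chain gives $f(w)=0$ for almost every $w$, a contradiction. So $\mu=1$, and $f$ takes the same value on all marks of $\cP_w$. By \eqref{e:palm}, $f(w')=f(w)$ for almost every $(w,w')\in W^2$.
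\end{proof}

\subsection{Reduction to a scalar equation}

We have $\cK\Pi=\Pi\cK=\Pi$. By Lemmas \ref{l:comp} and \ref{l:inv}, $\cS$ is a contraction of $L^2$ with compact square and no eigenvalue of modulus one. Its spectral radius is therefore less than one. Since $\cS^n=\cK^n-\Pi$ has norm at most $2$ on $L^1$ and $L^\infty$, interpolation gives exponential decay on $L^p$ for $1<p<\infty$.

Let $\cE=\cK_{z,k}-\cK$. We have $|e^{-(z-ik\cdot v)\xi}-1|\le\min(2,\eta\xi)$. Schur's test and \eqref{e:unif} give $\|\cE\|_{L^p\to L^p}\lesssim\eta\log(1/\eta)$ for small $\eta$. Hence $B=1-\cS-\cE$ has a uniformly bounded inverse. On constants the logarithm disappears, because \eqref{e:mom} gives
\begin{equation}\label{e:E}
\|\cE1\|_2\le\eta\,\|\E[\xi\mid X]\|_2\lesssim\eta,\qquad|\langle\cE f\rangle|\le\eta\,\|\E[\xi\mid X']\|_2\,\|f\|_2\lesssim\eta\|f\|_2 .
\end{equation}
From $\cS1=0$ and $\Pi\cS=0$ we obtain
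\begin{equation}\label{e:id}
\phi=1+B^{-1}\cE1,\qquad\langle B^{-1}g\rangle=\langle g\rangle+\langle\cE B^{-1}g\rangle,
\end{equation}
and \eqref{e:mode} follows. Finally, $(1-\cK_{z,k})r=g$ reads $Br=g+\langle r\rangle$. Applying $B^{-1}$ and then averaging gives \eqref{e:red}. This proves Proposition \ref{p:mode}.

\section{Scaling of the dispersion function (Proof of Proposition \ref{p:scaling})}\label{s:scaling}

Write $\alpha=z-ik\cdot v$, so that $\re\alpha\ge0$ and $|\alpha|\le\eta$. By \eqref{e:E} and \eqref{e:id},
\[
\cD(z,k)=-\langle B^{-1}\cE1\rangle=\E\big[1-e^{-\alpha\xi}\big]+O(\eta^2).
\]
We cut off at $\xi=1/\eta$, where one flight covers a macroscopic distance:
\[
1-e^{-\alpha\xi}=\alpha\xi-\tfrac12\alpha^2\xi^2\one_{\{\eta\xi\le1\}}+O\big(\eta^3\xi^3\one_{\{\eta\xi\le1\}}+\eta\xi\one_{\{\eta\xi>1\}}\big).
\]
By \eqref{e:tail}, the remainder has expectation $O(\eta^2)$, and $\E[\xi^2\one_{\{\eta\xi\le1\}}]\sim2\bar\xi c_*\log(1/\eta)$. By rotation invariance, $v$ is uniform and independent of $\xi$. Thus $\E\alpha=z$ and $\E\alpha^2=z^2-|k|^2/d$, which yields
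\[
\cD(z,k)=\bar\xi\Big[z+(c_*+o(1))\Big(\frac{|k|^2}{d}-z^2\Big)\log\frac1\eta\Big]+O(\eta^2)\qquad\text{as }\eta\to0 .
\]
At the point $(\lambda\gamma(\ve),\ve k)$ we have $\eta\sim\ve|k|$. Dividing by $\gamma(\ve)$ proves Proposition \ref{p:scaling}.

\section{Convergence}\label{s:conv}

\subsection{The semigroup in Fourier space}

By Proposition \ref{p:mode}, the chain of flights started from $\pi$ is ergodic. The time of the $j$-th collision is therefore asymptotic to $j\bar\xi$, and collisions do not accumulate. Under $\cM$, the law of $\sigma Y$ is absolutely continuous with respect to $\pi$, by \eqref{d:M}. Since $\cM$ is stationary,
\[
T_k(t)\psi(\tau,Y):=\E_{\tau,Y}\big[e^{ik\cdot(Q(t)-Q(0))}\psi(\tau(t),Y(t))\big]
\]
is a strongly continuous contraction semigroup on $L^2(\cM)$.

\begin{lemma}\label{l:sg}
For $k\ne0$, $\ \sup_{t\ge0}\big\|T_{\ve k}(t/\gamma(\ve))1-e^{-\kappa|k|^2t}\big\|_{L^2(\cM)}\to0$ as $\ve\to0$.
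\end{lemma}

\begin{proof}
Write $\gamma=\gamma(\ve)$, $a=\kappa|k|^2$ and $\alpha=\gamma-i\ve k\cdot v$. For a particle leaving a scatterer in the state $X$ at time zero, put
\[
r(X)=\E_X\int_0^\infty e^{-\gamma t+i\ve k\cdot(Q(t)-Q(0))}\dd t,\qquad|\gamma r|\le1 .
\]
Splitting the integral at the next collision gives $(1-\cK_{\gamma,\ve k})r=g$, where $g=\E[(1-e^{-\alpha\xi})/\alpha\mid X]$. By \eqref{e:mom} and dominated convergence, $g\to\E[\xi\mid X]$ in $L^2$. Hence $\langle B^{-1}g\rangle\to\bar\xi$ and $\phi\to1$, by \eqref{e:mode}. Now \eqref{e:red} and Proposition \ref{p:scaling} give $\gamma r\to(1+a)^{-1}$ in $L^2$.

Let $\mathcal G_\ve$ be the generator of $U_\ve(t):=T_{\ve k}(t/\gamma)$. By bounded convergence,
\[
\psi_\ve:=(1-\mathcal G_\ve)^{-1}1=\gamma\,\frac{1-e^{-\alpha\tau}}{\alpha}+e^{-\alpha\tau}\,\gamma r(\sigma Y)\longrightarrow\frac1{1+a}\quad\text{in }L^2(\cM).
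\]
Therefore $(\mathcal G_\ve+a)\psi_\ve=(1+a)\psi_\ve-1\to0$. Duhamel's formula gives
\[
\|U_\ve(t)\psi_\ve-e^{-at}\psi_\ve\|=\Big\|\int_0^te^{-a(t-t')}U_\ve(t')(\mathcal G_\ve+a)\psi_\ve\dd t'\Big\|\le a^{-1}\|(\mathcal G_\ve+a)\psi_\ve\| .
\]
As $U_\ve(t)$ is a contraction, we may replace $\psi_\ve$ by its constant limit.
\end{proof}

\subsection{Derivation of the macroscopic dynamics}

With the Fourier transform $\hat\rho(k)=\int e^{ik\cdot q}\rho\dd q$, we have
\[
\hat\rho_\ve(t,k)=\int\hat h_I(k,\cdot)\,T_{\ve k}(t/\gamma(\ve))1\dd\cM .
\]
Lemma \ref{l:sg} shows that $\sup_t|\hat\rho_\ve-\hat\rho|(t,k)\to0$ for almost every $k$. This supremum is at most $2\|\hat h_I(k,\cdot)\|_{L^2(\cM)}$, which is square integrable in $k$. Dominated convergence and Plancherel's theorem prove (ii).

For (iii), take $0=t_0<\dots<t_n$. By the Markov property, the joint characteristic function of the increments of $\ve Q(t/\gamma)$, given the initial state, is
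\[
T_{\ve k_1}\big((t_1-t_0)/\gamma\big)\cdots T_{\ve k_n}\big((t_n-t_{n-1})/\gamma\big)1 .
\]
It is bounded by one. By Lemma \ref{l:sg}, applied from right to left, it converges in $L^2(\cM)$ to $\prod_je^{-\kappa|k_j|^2(t_j-t_{j-1})}$. We may therefore integrate against any initial density. For $T=1/\gamma(\ve)$ we have $\ve^2T\log T\to2$. This gives the convergence of the finite-dimensional distributions in (iii).

It remains to prove tightness, for which we use a standard martingale approximation. Let $X_0,X_1,\dots$ be the states after the successive collisions, and let $\xi_jv_j$ be the displacement during the flight from $X_j$. The path $Q$ is linear between collisions, and the collision times are asymptotic to $j\bar\xi$. So it suffices to show that, for each $\theta>0$,
\begin{equation}\label{e:tight}
\lim_{\delta\to0}\limsup_{n\to\infty}\PP\Big(\max_{\substack{0\le i\le j\le n\\ j-i\le\delta n}}\Big|\sum_{l=i}^{j-1}\xi_lv_l\Big|>\theta\sqrt{n\log n}\Big)=0 .
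\end{equation}
This property passes to absolutely continuous laws, so we take $X_0\sim\pi$.

Let $\beta=\sqrt n(\log n)^{1/4}$. Since $n\PP(\xi>\beta)\to0$, we may replace $\xi_jv_j$ by $J_j=\xi_jv_j\one_{\{\xi_j\le\beta\}}$. The function $g(X_j)=\E[J_j\mid X_j]$ has mean zero by rotation invariance, and $\|g\|_2\lesssim1$ by \eqref{e:mom}. With $h=(1-\cS)^{-1}g$,
\[
\sum_{l<j}g(X_l)=h(X_0)-h(X_j)+\sum_{l<j}\big(h(X_{l+1})-\cK h(X_l)\big).
\]
By Doob's inequality, the maximum of this sum over $j\le n$ has second moment $O(n)$. It is negligible in \eqref{e:tight}.

We are left with the martingale $N_j=\sum_{l<j}(J_l-g(X_l))$. Put $e(X_j)=\E[|J_j|^2\mid X_j]$. By \eqref{e:tail}, $\langle e\rangle\lesssim\log n$ and $\|e\|_2^2\le\E|J_0|^4\lesssim\beta^2$. The Burkholder--Rosenthal inequality and the decay of $\cS^j$ give
\[
\E\max_{j\le L}|N_j|^4\lesssim\E\Big(\sum_{j<L}e(X_j)\Big)^2+L\beta^2\lesssim L^2\log^2n+L\beta^2 .
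\]
Cover $[0,n]$ by $O(1/\delta)$ blocks of length $L=\lceil\delta n\rceil$. By stationarity and Markov's inequality, the upper limit in \eqref{e:tight} is $O(\delta\theta^{-4})$. This proves (iii).

\subsection{The velocity autocorrelation}

Write $\cK_z=\cK_{z,0}$. These operators commute with the rotations acting on $(v,s)$. They therefore preserve the space $L^p_0$ of functions in $L^p$ whose average over rotations vanishes.

\begin{lemma}\label{l:res}
For $1<p<\infty$, the operator $R_z:=(1-\cK_z)^{-1}$ is bounded on $L_0^p$, uniformly in $\re z\ge0$.
\end{lemma}

\begin{proof}
On $L^p_0$ we have $\Pi=0$, so $R_z=B^{-1}$ for small $|z|$. For the other values, by interpolation with $L^1$ and $L^\infty$, it suffices to show that $\sup_{|z|\ge\delta}\|\cK_z\|_{L^2\to L^2}<1$ for each $\delta>0$.

Up to composition with $\sigma$, the operator $\cK_z$ acts separately for each $v$. By rotation invariance, its norm is that of the operator on $L^2(D_v\times W)$ with kernel $K_z=\int_0^\infty e^{-z\xi}K\dd\xi$, for one fixed $v$. By \eqref{e:unif}, truncating at $\xi=T$ changes this operator by $O(1/T)$ in norm. The truncated kernel is bounded by $T$. It is continuous in $z$, and tends to zero pointwise as $|z|\to\infty$ by the Riemann--Lebesgue lemma. Hence the operator is compact, depends continuously on $z$ in norm, and tends to zero as $|z|\to\infty$.

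For $z\ne0$ we have $|K_z|<K_0$ wherever $K_0>0$. A compact operator attains its norm, and $K_0$ defines a contraction. So the norm is less than one for each $z\ne0$, and the claim follows.
\end{proof}

By rotation invariance, conditioning on $v$ does not change the expectations in (iv). We therefore start from $\cM$ and write
\[
\E\,V(0)\cdot V(t)=F(t)+C(t),
\]
where the continuous function $C$ collects the paths with at least one collision. We must show that $tC(t)\to0$. Put
\[
e_z(\xi)=\frac{1-e^{-z\xi}}{z},\qquad g_z^-=\E[v\,e_z(\xi)\mid X'],\qquad g_z^+=\E[v\,e_z(\xi)\mid X].
\]
These vector-valued functions are equivariant under rotations, so their components have zero average over rotations. Summing over the number of collisions and using \eqref{d:M}, we find for $\re z>0$
\[
\tilde C(z):=\int_0^\infty e^{-zt}C(t)\dd t=\bar\xi^{-1}\langle g_z^-\cdot R_zg_z^+\rangle .
\]
We have $|e_z|\le\min(\xi,2/|z|)$ and $|\partial_ze_z|\lesssim\min(\xi^2,\xi/|z|)\le\xi^{4/3}|z|^{-2/3}$. By \eqref{e:mom},
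\[
\|g_z^\pm\|_8\lesssim\min(1,|z|^{-1}),\qquad\|\partial_zg_z^\pm\|_2\lesssim\min(|z|^{-2/3},|z|^{-1}).
\]
Let $R_z^T$ be the transpose of $R_z$. It is uniformly bounded on $L^8_0$, by Lemma \ref{l:res} with $p=8/7$. Differentiation gives
\[
\bar\xi\,\tilde C'(z)=\langle\partial_zg_z^-\cdot R_zg_z^+\rangle+\langle g_z^-\cdot R_z\partial_zg_z^+\rangle-\E\big[\xi e^{-z\xi}\,(R_z^Tg_z^-)(X)\cdot(R_zg_z^+)(X')\big].
\]
In the last term we use H\"older's inequality with exponents $(4/3,8,8)$, noting that $\E\xi^{4/3}<\infty$. Altogether,
\[
|\tilde C'(z)|\lesssim\min(|z|^{-2/3},|z|^{-2}).
\]
Thus $\tilde C'$ belongs to the Hardy space $H^1$ of the right half-plane, and $\tilde C'(x+i\,\cdot)$ converges in $L^1(\R)$ as $x\downarrow0$. Since $\tilde C'$ is the Laplace transform of $-tC(t)$, Fourier inversion shows that $tC(t)$ is the Fourier transform of an integrable function. By the Riemann--Lebesgue lemma, $tC(t)\to0$.

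Together with (i), this gives $\E\,V(0)\cdot V(t)\sim c_*/t$. By stationarity,
\[
\E|Q(t)-Q(0)|^2=2\int_0^t(t-t')\,\E\,V(0)\cdot V(t')\dd t'\sim2c_*\,t\log t .
\]
This proves (iv) and completes the proof of Theorem \ref{t:main}.

\end{document}
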